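# A Cheeger–Müller theorem for stratified spaces of arbitrary depth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that analytic torsion equals the Reidemeister torsion of intersection cohomology on every compact smoothly stratified pseudomanifold whose strata are odd-dimensional, for every even wedge metric. The depth is arbitrary, and the links need not be acyclic, be isospectral, or have a spectral gap. For strata of arbitrary dimensions we prove the relative form of the theorem. The proofs rest on a complete heat trace expansion, valid for all iterated wedge metrics, and on a doubling formula.

## 1. Introduction

Cheeger [C1] and Müller [Mü1, Mü2] proved the conjecture of Ray and Singer [RS] that analytic and Reidemeister torsion agree on closed manifolds. The problem of extending this to stratified spaces goes back to Cheeger's spectral geometry of singular spaces [C3] and to Dar [D]. Mazzeo and Vertman [MV] call it "a natural and still-outstanding open problem". It motivated their heat kernel calculus on edges, which [V] extends to non-Friedrichs boundary conditions.

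### Previous results

* For **isolated conical singularities**, Ludwig [Lu1] and Hartmann–Spreafico [HS] proved comparison theorems. In general these contain a contribution from the cone.
* For **one odd-dimensional edge in an odd-dimensional space**, Mazzeo–Vertman [MV] showed that analytic torsion is invariant under deformations of even metrics with isospectral links. Albin–Rochon–Sher [ARS] identified it when the coefficients are acyclic on the links and the link Laplacians have no spectrum in $[0,4]$. This excludes trivial coefficients. Hartmann–Vertman [HV] treated cone metrics along a submanifold of a smooth manifold.
* In **higher depth**, trace expansions are known under spectral gap conditions on the links [AGR, HLV]. Ludwig [Lu2] constructed a conjectural topological side for a comparison theorem.

To my knowledge, no comparison theorem was known for general spaces of depth at least two, or for a general edge with trivial coefficients.

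### New results

Let $X$ be a compact smoothly stratified pseudomanifold of dimension $n$, with regular part $X^\circ$ and wedge metric $g$. Let $F$ be a flat real vector bundle on $X^\circ$ with a bundle metric $h$. These terms, and *evenness* of metrics, are defined in §2. Even metrics always exist.

Let $d$ be the exterior derivative on $F$-valued $L^2$ forms, with its maximal domain. Put $D=d+d^*$ and $\Delta=D^2$. The cohomology of $d$ is the intersection cohomology $IH^*(X;F)$ of upper middle perversity. The line
$$\det IH^*=\bigotimes_q(\det IH^q)^{(-1)^q}$$
carries the Ray–Singer metric $\|\cdot\|^{RS}$.

On each stratum $S$, the local intersection cohomology groups form flat bundles $\mathcal H^j_S$. Call $F$ *unimodular along the strata* if every line bundle
$$\mathcal D_S=\bigotimes_j(\det\mathcal H^j_S)^{(-1)^j}$$
admits a flat metric $\mu_S$. Triangulations of the strata then define a Reidemeister metric $\|\cdot\|^R$ on $\det IH^*$ (§5.2). It is a sheaf-theoretic version of Dar's intersection torsion.

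**Theorem A.** *Suppose that all strata of $X$ have odd dimension and that $g,h$ are even. Then the zeta functions of the $\Delta_q$ are regular at $0$, and $\|\cdot\|^{RS}$ is independent of $g$ and $h$. If $F$ is unimodular along the strata, then $\|\cdot\|^R$ is independent of the $\mu_S$, and*
$$\|\cdot\|^{RS}=\|\cdot\|^{R}.$$
*The unimodularity hypothesis holds in each of the following cases:*

1. *$F$ contains a flat lattice, for example if $F$ is trivial;*
2. *$F$ has a flat metric and $X^\circ$ is orientable;*
3. *$\det F$ has a flat metric and $IH^*(L;F)=0$ for all links $L$.*

Examples of such spaces are links of pure-dimensional complex analytic singularities and circle bundles over complex projective varieties.

**Corollary B.** *In case 1, let $IH^q_{\mathbb Z}$ be the intersection cohomology with coefficients in the lattice, defined by Deligne's sheaf. Let $R_q$ be the covolume of its image in the space of $L^2$ harmonic $q$-forms. Then*
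$$\prod_q(\det\Delta_q)^{(-1)^{q+1}q/2}=\prod_q\left(\frac{R_q}{|\operatorname{Tors}IH^q_{\mathbb Z}|}\right)^{(-1)^q}.$$

For arbitrary $X$, and $F$ unimodular along the strata with chosen $\mu_S$, define
$$\delta(X,F)=\log\big(\|\cdot\|^{RS}/\|\cdot\|^R\big).$$

**Theorem C.** *Let the strata of $X$ have arbitrary dimensions. No Witt condition is assumed.*

1. *Let $E$ be a flat orthogonal bundle of rank $m$ on $X$. For all wedge metrics, and with the induced data on $F\otimes E$,*
$$\delta(X,F\otimes E)=m\,\delta(X,F).$$
*Thus, for two orthogonal representations of $\pi_1X$ of equal rank, the quotient of the analytic torsions equals the quotient of the Reidemeister torsions.*
2. *If $n$ is odd and $g,h$ are even, then $\delta(X,F)$ depends only on the germ of $(X,g,F,h,\mu)$ along the closure of the even-dimensional strata.*

Even-dimensional strata do contribute in general, already for isolated cones [HS]. Theorem C localizes their contribution but does not compute it.

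The analytic input is the following. For the Laplacian of the $L^2$ de Rham complex, it removes the depth, isospectrality and submersion hypotheses of [MV, V] and the gap hypotheses of [AGR, HLV].

**Theorem D.** *For arbitrary $X,g,F,h$ and any smooth degree-preserving endomorphism $a$ of the bundle of $F$-valued wedge forms,*
$$\operatorname{Tr}(ae^{-t\Delta})\sim\sum_{j\ge -n}\ \sum_{k=0}^{\operatorname{depth}X}c_{jk}\,t^{j/2}\log^k t\qquad(t\to0),$$
*uniformly in compact smooth families. If $g,h,a$ are even and $j\le0$, then $c_{jk}=0$ unless $j\equiv\dim S \pmod 2$ for some stratum $S$ whose closure meets $\operatorname{supp}a$.*

### Method

Theorem D is proved by rescaling, as in [C3], using finite propagation speed [CGT] and a form of the singular asymptotics lemma [BS]. Indicial roots never appear, because the domain of $d$ does not depend on the metric. The use of parity comes from [MV].

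We then show that $\delta$ of a space cut into two pieces is the average of $\delta$ of their doubles. This adapts the deformation idea of Vishik [Vi] and Lesch [Le]. Repeated doubling reduces the problem to products. These are handled by a cut-and-paste computation in the spirit of [KKNO] and of the surgery arguments in [C1, Mü1]. The smooth Cheeger–Müller theorem is not used.

## 2. Spaces and metrics

### 2.1. Charts

We use smoothly stratified pseudomanifolds as in [ALMP], with connected strata. They are defined by induction on depth, depth zero meaning a smooth manifold.

A point of a $b$-dimensional singular stratum has a chart onto a neighbourhood of the origin in
$$\mathbb R^b_y\times C(L),\qquad C(L)=\big([0,\infty)_x\times L_z\big)/(\{0\}\times L).$$
The link $L$ is a compact such space, of smaller depth and of dimension $\ell=n-b-1\ge1$. Off the axis $x=0$, the chart is an isomorphism onto an open subset of $\mathbb R^b\times(0,\infty)\times L$. Near the axis, changes of chart have the form
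$$(y,x,z)\mapsto(y'(y),x,\theta_y(z)),\tag{2.1}$$
where $\theta_y$ is a smooth family of isomorphisms of links. The point has depth $1+\operatorname{depth}L$. Regular points have depth zero, and for them the cone factor is omitted.

Replacing cones inductively by cylinders gives a compact manifold with corners $\widetilde X$ with interior $X^\circ$. Likewise, each stratum $S$ is the interior of a compact manifold with corners $\widetilde S$.

### 2.2. Wedge metrics and evenness

A *wedge coframe* in a chart consists of $dy$, $dx$ and $xe$, where $e$ is a local wedge coframe of $L$. A tensor is *smooth* if its coefficients, in wedge coframes and flat frames of $F$, are smooth on $\widetilde X$.

The *wedge metric* $g$ and the bundle metric $h$ are required to be smooth and positive definite up to the boundary in these frames. Any two choices are uniformly comparable.

The reflection $x\mapsto-x$ fixes $dy$ and changes the signs of $dx$ and $xe$. A smooth tensor is *even* if, in each chart $\mathbb R^b\times C(L)$, the Taylor polynomials of degree $b$ in $x$ of its coefficients define a reflection-invariant tensor. This condition is preserved by (2.1). It includes the even metrics of [MV] and [ARS].

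### 2.3. Cutting and doubling

A function is *controlled* if, near the centre of each chart, it is a smooth function of $y$ alone. Controlled functions are Lipschitz and even. Products of bump functions in $y$ and $x$, the latter constant near $x=0$, give controlled partitions of unity. Patching the metrics $dy^2+dx^2+x^2g_L$ inductively gives wedge metrics that are even to all orders. The same works for $h$.

Let $\gamma$ be controlled, with $0$ a regular value on every stratum. Put
$$Y=\gamma^{-1}(0),\qquad M_\pm=\{\pm\gamma\ge0\}.$$
Near $Y$ we may take $y_1=\gamma$, so $Y$ is a stratified pseudomanifold. It has a collar $(-2,2)_u\times Y$. To obtain one, patch the fields $\partial/\partial y_1$ with a controlled partition of unity. The resulting flow has the form (2.1).

On the collar, $F$ is pulled back from $Y$. By a change near $Y$ we can make the metrics equal to $du^2+g_Y$ and $h_Y$ there, keeping them even if they were even.

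For $i,j\in\{+,-\}$ put $X_{ij}=M_i\cup_YM_j$. Then $X_{+-}\cong X_{-+}\cong X$, while $X_{++}$ and $X_{--}$ are the doubles. They inherit $F$, the $\mu_S$, and any metrics that are products on the collar. Reparametrizing the collar gives
$$X_{\pm\pm}\cong\{(q,u)\in X\times\mathbb R: u^2=\pm\gamma(q)\},\tag{2.2}$$
with flat bundles pulled back from $X$.

## 3. The $L^2$ complex

A Hilbert complex is a finite complex of Hilbert spaces with closed, densely defined differentials. We complexify when convenient. Call such a complex *tame* if $\Delta$ has discrete spectrum with polynomially bounded counting function. Equivalently, the inclusion of $\operatorname{Dom}D$ into the Hilbert space lies in some Schatten class.

Tameness is preserved by bounded perturbations of $D$. It is also preserved by passing to an equivalent inner product. Indeed, the cohomology is unchanged, and the nonzero eigenvalues are the min–max values of $\|du\|^2/\operatorname{dist}(u,\ker d)^2$. Both statements hold with uniform bounds in compact families.

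The next lemma is known for trivial coefficients [C2, AC]. We include a proof.

**Lemma 3.1.** *The $L^2$ complex of $X$ is tame. So is the maximal complex of the cone $c(L)=(0,1)\times L^\circ$ with metric $dx^2+x^2g_L$. The cohomology of $c(L)$ equals that of $L$ in degrees $k\le\ell/2$ and vanishes in higher degrees.*

*Proof.* Assume inductively that the complex of $L$ is tame. It is an orthogonal sum of lines spanned by harmonic forms and of planes spanned by $\phi$ and $\lambda^{-1/2}d\phi$. Here $\phi$ is a coexact unit eigenform with eigenvalue $\lambda>0$.

Each summand defines a closed subspace of forms $\alpha(x)+dx\wedge\alpha'(x)$ on the cone. The projection onto this subspace commutes with the maximal $d$. To see this, test the distributional equation for $d$ against compactly supported forms on $L^\circ$. These are dense in $\operatorname{Dom}d_L^*$, so we may also test against eigenforms. The cone complex therefore splits. Let $k$ be the lowest degree of a summand and put $c=\ell-2k$.

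A line gives the maximal operator $\partial_x$ on $L^2(x^cdx)$. It has a right inverse, namely $\int_0^x$ if $c\le0$ and $-\int_x^1$ if $c>0$. After conjugation to $L^2(dx)$ the integral kernel is bounded by $1$, so this inverse is Hilbert–Schmidt. The kernel of $\partial_x$ consists of the constants if $c\ge0$ and is zero otherwise.

A plane gives the complex
$$L^2(x^c)\to L^2(x^c)\oplus L^2(x^{c-2})\to L^2(x^{c-2}),$$
$$u\mapsto(u',\sqrt\lambda\,u),\qquad(v,w)\mapsto w'-\sqrt\lambda\,v.$$
A closed pair $(v,w)$ equals $d(w/\sqrt\lambda)$. The spectrum is therefore determined by the two end degrees. In the first, the quadratic form is
$$\int_0^1\big(|u'|^2+\lambda x^{-2}|u|^2\big)x^c\,dx.$$
In the last, multiplying the unknown by $x^{c-2}$ gives a restriction of the same form, with $2-c$ in place of $c$.

These forms are bounded below by $\lambda$. So the summand is acyclic, and it has no spectrum in $[0,\Lambda]$ if $\lambda>\Lambda$. If $\lambda\le\Lambda$, use Neumann bracketing at $\epsilon=(\lambda/2\Lambda)^{1/2}$. On $(0,\epsilon)$ the form is at least $2\Lambda$. On $(\epsilon,1)$ the weight varies by a factor polynomial in $\Lambda$, so there are polynomially many eigenvalues up to $\Lambda$. Summing over $\lambda\le\Lambda$ proves the claims about the cone.

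By Fourier series, $T^b\times c(L)$ is tame, as is $T^n$. Take a controlled partition of unity $\varphi_\nu$ with small supports. Multiplication by $\varphi_\nu$ preserves the domains of $d$ and $d^*$. It thus maps $\operatorname{Dom}D$ boundedly into the corresponding domain on one of these models, equipped with equivalent metrics that agree with $g,h$ near $\operatorname{supp}\varphi_\nu$. So the inclusion $\operatorname{Dom}D\to L^2$ is a finite sum of Schatten class operators. ∎

The same splitting, without weights, shows that multiplying by a bounded interval does not change the cohomology.

Let $\mathcal L$ be the complex of sheaves on $X$ of forms $\omega$ with $\omega$ and $d\omega$ locally in $L^2$. These sheaves are fine. The stalk cohomology along a singular stratum $S$ is $\mathcal H^j_S=H^j_{(2)}(L;F)$ for $j\le\ell/2$, and zero otherwise. On a regular stratum it is $F$, in degree zero. By the axiomatic characterization in [GM], $\mathcal L$ is Deligne's sheaf of upper middle perversity. This is Cheeger's theorem [C2].

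Let $\mathcal P$ be the Fréchet space of even functions $f$ whose Fourier transform is smooth and supported in $[-1,1]$. Cut the Fourier transform of the Gaussian into pieces supported in $m-2\le|\xi|\le m$. This gives
$$e^{-\lambda^2}=\sum_{m\ge1}f_m(m\lambda),\qquad\{m^Nf_m\}_m\text{ bounded in }\mathcal P\text{ for every }N.\tag{3.1}$$

**Lemma 3.2 (smooth dependence).** *Equip a tame complex with equivalent graded inner products $\langle A_p\cdot,\cdot\rangle$. Suppose $A_p$ is smooth in operator norm for $p$ in a compact box. Then $p\mapsto f(D_p)$ is smooth in trace norm, with bounds uniform for $f$ in bounded subsets of $\mathcal P$.*

*Proof.* Let $V=\operatorname{Dom}d$ with the graph norm. This space does not depend on $p$. For $\operatorname{Im}z=1$, the form
$$\langle A_pdu,dv\rangle-z^2\langle A_pu,v\rangle$$
defines an isomorphism $T_p(z):V\to V'$. By the spectral theorem its inverse is polynomially bounded in $z$. The same then holds for all $p$-derivatives of the inverse.

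Let $d'$ be the transpose of the bounded map $d:V\to L^2$. Checking on the three summands of the Hodge decomposition gives
$$(\Delta_p-z^2)^{-1}=T_p(z)^{-1}A_p+z^{-2}\,d\,T_p(z)^{-1}d'A_p.$$
Since
$$f(D_p)=\frac1{\pi i}\int_{\operatorname{Im}z=1}zf(z)(\Delta_p-z^2)^{-1}dz,$$
the family $K_p=f(D_p)$ is smooth in operator norm.

By tameness, its singular values satisfy $s_j(K_p)\le C_Nj^{-N}$ for every $N$. A derivative $\partial^\nu K_p$ differs by $O(\eta)$ in operator norm from a difference quotient of step $\eta$. That quotient involves a fixed number $m$ of values of $K$. Hence
$$s_{mj}(\partial^\nu K_p)\le C_{N,\nu}\big(\eta^{-|\nu|}j^{-N}+\eta\big).$$
Take $\eta$ proportional to $j^{-2}$ and $N=2|\nu|+2$. All derivatives are then bounded in trace norm, and Taylor's formula gives smoothness in that norm. ∎

**Lemma 3.3 (locality).** *Let two spaces carry bounded Lipschitz functions $\rho$ with $\|[D,\rho]\|\le c$. Suppose that they are identified over $\{\rho<1\}$, together with their bundles and metrics. Let $a$ be a bounded endomorphism supported in $\{\rho\le0\}$. Then the two traces $\operatorname{Tr}(af(sD))$ agree for $f\in\mathcal P$ and $cs<1$. The two traces $\operatorname{Tr}(ae^{-t\Delta})$ differ by $O(t^\infty)$, uniformly in compact families.*

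*Proof.* The Leibniz rule and Gronwall's inequality give
$$\|e^{\kappa\rho}e^{i\xi D}v\|\le e^{c\kappa|\xi|}\|e^{\kappa\rho}v\|\qquad(\kappa>0).$$
Let $\kappa\to\infty$. A wave starting in $\{\rho\le0\}$ then stays in $\{\rho\le c|\xi|\}$. The domains of $d$ and $d^*$ are local. So for $c|\xi|<1$ this wave solves both wave equations, and the two evolutions agree by uniqueness.

Fourier inversion gives the first claim. For the second, use (3.1) with $s=\sqrt t$. The terms with $cms<1$ agree. The others sum to $O(t^\infty)$ by tameness. ∎

## 4. The heat trace

Let $u$ be a continuous function on $(0,1]$ with values in a Fréchet space. We say that $u$ *has an expansion* if there are polynomials $p_j$, indexed by the integers $j\ge j_0$, such that for every $N$
$$u(s)=\sum_{j<N}s^jp_j(\log s)+O(s^{N-1/2}).$$
Its *exponents* are the $j$ with $p_j\neq0$.

**Lemma 4.1.** *Suppose that $H(\sigma,r)$ has an expansion in $\sigma$ with values in $C^\infty([0,1]_r)$. Let $H_m(\sigma)$ be its Taylor coefficients at $r=0$. Then*
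$$\int_s^1r^{-b}H(s/r,r)\,\frac{dr}r$$
*has an expansion. Each exponent is an exponent of $H$, or equals $m-b$ with $H_m\ne0$. The logarithmic degree rises by at most one. The same holds with smooth parameters.*

*Proof.* Write
$$H=\sum_{m<N+b}r^mH_m(\sigma)+r^{N+b}H'(\sigma,r).$$
The functions $H_m$ and $H'$ have expansions whose exponents are among those of $H$. The $m$-th term contributes
$$s^{m-b}\int_s^1\sigma^{b-m-1}H_m(\sigma)\,d\sigma.$$
Termwise integration gives a multiple of $s^{m-b}$, plus an expansion with the exponents of $H_m$ and at most one more logarithm.

The last term contributes $\int_s^1r^{N-1}H'(s/r,r)\,dr$. Insert the expansion of $H'$ over the exponents $j<N$. Its remainder contributes $O(s^{N-1/2}\int_0^1r^{-1/2}dr)$. Each other term has the form
$$s^j\int_s^1r^{N-1-j}\log^k(s/r)\,v(r)\,dr$$
with $v$ smooth. Replacing the lower limit by $0$ changes this by $O(s^N)$ and leaves $s^j$ times a polynomial in $\log s$ of degree at most $k$. ∎

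**Proposition 4.2.** *Let $g,h,a$ depend smoothly on a parameter in a compact box $P$. Let $a$ be supported in a compact set $K$ whose points have depth at most $e$. Then $\operatorname{Tr}(af(sD))$ has an expansion in $C^\infty(P)$, uniformly for $f$ in bounded subsets of $\mathcal P$. Its exponents are at least $-n$, and its logarithmic degree is at most $e$.*

*If the data are even, each exponent $j\le0$ has the parity of $\dim S$ for some stratum $S$ whose closure meets $K$.*

*Proof.* We induct on $e$, simultaneously for all compact $X$. For $s$ bounded away from zero, Lemma 3.2 gives the required continuity and bounds. By a controlled partition of unity, we may assume that $a$ is supported very near a point $q\in K$, in a chart $\mathbb R^b\times C(L)$ centred at $q$.

*Step 1: rescaling.* Put
$$\Phi_{w,r}(y,x,z)=(w+ry,rx,z).$$
This map multiplies the wedge coframe by $r$. Hence the coefficients of
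$$g_{w,r}=r^{-2}\Phi_{w,r}^*g,\qquad h_{w,r}=\Phi_{w,r}^*h,\qquad a_{w,r}=\Phi_{w,r}^*a$$
are those of $g,h,a$ evaluated at $(w+ry,rx,z)$. They are smooth in $(w,r)$ down to $r=0$.

The gradient of $\rho_0=(|y|^2+x^2)^{1/2}$ is bounded by one constant $c$ for all these metrics. Fix $R>3+c$. Choose $r_0>0$ and a box of values of $w$ so small that the rescaled data are defined on $\{\rho_0\le R+1\}$ for $0\le r\le r_0$. Shrinking $r_0$ and the support of $a$, we may assume that this support lies in $\{\rho_0\le r_0\}$ and that the box contains $\{|w|\le2r_0\}$.

Embed $\{\rho_0\le R+1\}$ in the compact space $W=T^b\times\Sigma L$, where $\Sigma L$ is the suspension. Pull $F$ back from $L$. Using a cutoff in $\rho_0$, interpolate between the rescaled metrics on $\{\rho_0\le R\}$ and fixed even metrics on $W$. Call the resulting operators $D_{w,r}$.

*Step 2: decomposition into scales.* Choose $\kappa\in C_c^\infty(|y|<1)$ with $\kappa(-y)=\kappa(y)$ and $\int\kappa=1$. Choose $\beta\in C_c^\infty([0,2))$ equal to $1$ on $[0,1]$, and put $\psi(x)=-x\beta'(x)$. On the support of $a$, for $s\le r_0$,
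$$1=\beta(x/s)+\int_s^{r_0}\psi(x/r)\frac{dr}r,\qquad 1=r^{-b}\int\kappa\Big(\frac{y-w}r\Big)dw.$$
Insert these identities in the trace, rescale, and apply Lemma 3.3. The result is the exact formula
$$\operatorname{Tr}(af(sD))=s^{-b}G(s)+\int_s^{r_0}r^{-b}H(s/r,r)\frac{dr}r,\tag{4.1}$$
where
$$G(r)=\int\operatorname{Tr}_W\big(\kappa\beta\,a_{w,r}f(D_{w,r})\big)\,dw,$$
$$H(\sigma,r)=\int\operatorname{Tr}_W\big(\kappa\psi\,a_{w,r}f(\sigma D_{w,r})\big)\,dw.$$
If $q$ is regular, take $W=T^n$ and $\beta=1$. Then $H$ is absent, which starts the induction.

By Lemma 3.2, $G$ is smooth on $[0,r_0]$. The support of $\kappa\psi$ avoids the axis, so its points have depth less than $e$. Apply the induction hypothesis on $W$, with $(w,r)$ as additional parameters. It gives an expansion of $H$ in $\sigma$, smooth in $r$. Lemma 4.1 now gives the expansion of (4.1).

*Step 3: parity.* Suppose the data are even. Then the rescaled data are even too. The strata of $W$ whose closures meet $\operatorname{supp}\kappa\psi$ have the same dimensions as strata of $X$ whose closures contain $q$. By induction, the exponents inherited from $H$ are as claimed.

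The other exponents are $m-b$, where the $m$-th Taylor coefficient in $r$ of $G$ or $H$ is nonzero. We must show that these coefficients vanish for odd $m\le b$.

Replace the rescaled data by their Taylor polynomials of degree $b$ in $r$. These define metrics for small $r$ of either sign. For fixed $\sigma$, the replacement changes $G$ and $H$ by $O(r^{b+1})$. This follows from Lemma 3.2, treating the factor $r^{b+1}$ in the Taylor remainder as an independent parameter.

Let $\iota(y,x,z)=(-y,x,z)$. Replacing $r$ by $-r$ and pulling back by $\iota$ changes the argument $(w+ry,rx,z)$ into $(w+ry,-rx,z)$. On the wedge coframe, $\iota$ acts as minus the reflection in $x$. This overall sign has no effect on metrics or on degree-preserving endomorphisms.

By evenness, $\iota$ therefore carries the polynomial data at $-r$ to those at $r$ on $\{\rho_0\le R\}$. It also preserves $\kappa,\beta,\psi$. By Lemma 3.3, the traces for the polynomial data are even in $r$. ∎

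*Proof of Theorem D.* Put $s=\sqrt t$. By (3.1),
$$\operatorname{Tr}(ae^{-t\Delta})=\sum_m\operatorname{Tr}\big(af_m(msD)\big).$$
Apply Proposition 4.2 to the terms with $ms\le1$. Their coefficients and remainder constants decrease faster than any power of $m$, so the expansions can be summed. The terms with $ms>1$ contribute $O(s^\infty)$ by tameness, and so do the corresponding tails of the coefficient sums. ∎

## 5. The two metrics

All isomorphisms of determinant lines below are understood up to sign.

### 5.1. The Ray–Singer metric

Suppose that $\theta(t)$ has an expansion in $\sqrt t$ at zero and decays exponentially at infinity. Let $\mathcal M(\theta)$ be the coefficient of $z$ in the Laurent series at $0$ of the meromorphic continuation of
$$\frac1{\Gamma(z)}\int_0^\infty t^{z-1}\theta(t)\,dt.$$
If the expansion has no terms $t^0\log^kt$ with $k>0$, this function is regular at $0$. Its value there is the constant term of $\theta$.

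Define
$$\log\det\Delta_q=-\mathcal M\big(\operatorname{Tr}e^{-t\Delta_q}-\dim\ker\Delta_q\big),$$
$$\|\cdot\|^{RS}=|\cdot|_{L^2}\prod_q(\det\Delta_q)^{(-1)^qq/2}.\tag{5.1}$$
Here $|\cdot|_{L^2}$ is the metric defined by harmonic representatives.

More generally, take finitely many tame complexes $C_i$ with integer weights $m_i$. Formula (5.1) defines a *weighted Ray–Singer metric* on $\bigotimes_i(\det H^*(C_i))^{m_i}$ whenever the sums $\sum_im_i\operatorname{Tr}e^{-t\Delta_{i,q}}$ have expansions. The individual traces need not have them.

The following is the variation formula of [RS], arranged to use only the fixed domain of $d$. We write $\operatorname{Str}$ for the alternating trace.

**Lemma 5.1.** *Let the inner products $\langle A_{i,\tau}\cdot,\cdot\rangle$ depend real-analytically on $\tau\in[0,1]$, and put $\alpha_i=A_i^{-1}\partial_\tau A_i$. Suppose that*
$$\sum_im_i\operatorname{Str}(\alpha_ie^{-t\Delta_i})$$
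*has an expansion, uniform in $\tau$, with no terms $t^0\log^kt$ for any $k\ge0$. Then the weighted Ray–Singer metrics at $\tau=0$ and $\tau=1$ agree, provided they are defined.*

*Proof.* We suppress the weighted sum from the notation. Let $\theta(t)=\sum(-1)^qe^{-t\lambda}$, summed over the eigenvalues on coexact $q$-forms for all $q$. Then
$$\log\|\cdot\|^{RS}=\log|\cdot|_{L^2}+\tfrac12\mathcal M(\theta).$$
These eigenvalues solve $\langle A\,du,dv\rangle=\lambda\langle Au,v\rangle$ on the fixed space $\operatorname{Dom}d$. By analytic perturbation theory they are piecewise analytic in $\tau$. For a suitable orthonormal eigenbasis,
$$\partial_\tau\lambda=\langle\alpha\,du,du\rangle_\tau-\lambda\langle\alpha u,u\rangle_\tau.$$
The forms $du/\sqrt\lambda$ are an orthonormal basis of the exact forms. Summing, which tameness justifies, gives
$$\partial_\tau\theta=-t\,\partial_t\operatorname{Str}\big(\alpha(e^{-t\Delta}-\Pi)\big),$$
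where $\Pi$ is the harmonic projection.

Integrate in $\tau$, and integrate the Mellin transform by parts. By the hypothesis, the change in $\mathcal M(\theta)$ is $-\int_0^1\operatorname{Str}(\alpha\Pi)\,d\tau$. Harmonic representatives vary by exact forms, so $\partial_\tau\log|\cdot|_{L^2}=\frac12\operatorname{Str}(\alpha\Pi)$. The two changes cancel. ∎

**Corollary 5.2.** *Two pairs of even metrics give the same Ray–Singer metric if they agree near the closure of the even-dimensional strata. If all strata have odd dimension, the Ray–Singer metric is independent of the even metrics and the zeta functions are regular at zero.*

*Proof.* Join the metrics by a straight line. The endomorphism $\alpha$ is a natural algebraic expression in $g,h$ and their $\tau$-derivatives, so it is even. Theorem D excludes all terms $t^0\log^kt$, and Lemma 5.1 applies. For regularity, apply Theorem D to the projection onto $q$-forms. ∎

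### 5.2. The Reidemeister metric

We use the standard properties of determinants of complexes [Mi, KM]. A finite-dimensional complex satisfies $\det C\cong\det H^*(C)$. A short exact sequence gives
$$\det H^*(C)\cong\det H^*(C')\otimes\det H^*(C'').$$
These isomorphisms are compatible with each other and with exact $3\times3$ diagrams.

Filter $\mathcal L$ by extension by zero from the open sets $\bigcup_{\dim S\ge k}S$. Then filter each quotient by its canonical truncations. This gives the first isomorphism in
$$\det IH^*(X;F)\cong\bigotimes_{S,j}\big(\det H_c^*(S;\mathcal H^j_S)\big)^{(-1)^j}\cong\bigotimes_S\bigotimes_\sigma(\mathcal D_S)_\sigma^{(-1)^{\dim\sigma}}.\tag{5.2}$$
For the second, compute $H_c^*(S)=H^*(\widetilde S,\partial\widetilde S)$ with a smooth triangulation of $\widetilde S$. The index $\sigma$ runs over the simplices not contained in the boundary.

The flat metrics $\mu_S$ give a metric on the right side of (5.2). This defines $\|\cdot\|^R$. It is independent of the triangulations, by the subdivision invariance of the torsion of the pairs $(\widetilde S,\partial\widetilde S)$ [Mi, Mü2]. For a manifold with one stratum it is the classical Reidemeister metric.

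Multiplying $\mu_S$ by $c$ multiplies $\|\cdot\|^R$ by $c^{\chi_c(S)}$. The following observation, a form of a result of Sullivan [S], removes this ambiguity.

**Lemma 5.3.** *If all strata have odd dimension, then $\chi_c(S)=0$ for every stratum $S$.*

*Proof.* Since $\dim S$ is odd, $\chi_c(S)=-\frac12\chi(\partial\widetilde S)$. The boundary is a finite disjoint union of fibre bundles over lower-dimensional strata $S'$, with compact fibres. Its Euler characteristic is therefore a linear combination of the $\chi_c(S')$. These vanish by induction on dimension. ∎

Now cut $X$ as in §2.3. Let $C_i^{\rm abs}$ be the maximal complex of the interior of $M_i$. Let $C_j^{\rm rel}$ consist of the forms on $M_j$ whose extension by zero across $Y$ lies in the maximal domain. There is an exact sequence
$$0\to C_j^{\rm rel}\to C(X_{ij})\to C_i^{\rm abs}\to0.\tag{5.3}$$
Surjectivity follows by reflecting across $Y$ and cutting off. Reflection preserves the maximal domain, because pullback by $u\mapsto|u|$ commutes with the distributional $d$. This is a local fact on the regular part, proved by approximation with forms smooth up to $Y$.

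**Lemma 5.4.** *There are metrics on $\det H^*(C_i^{\rm abs})$ and on $\det H^*(C_j^{\rm rel})$, each depending only on its own piece, whose product under (5.3) is the Reidemeister metric of $X_{ij}$.*

*Proof.* The sequence
$$0\to\mathcal L_{M_j\setminus Y}\to\mathcal L\to\mathcal L_{M_i}\to0$$
of restrictions extended by zero maps to the sheaf version of (5.3). This map is a quasi-isomorphism on each term. Indeed, at a point of $Y$, a product neighbourhood and its half have the same $L^2$ cohomology.

The displayed sequence is split on stalks. It therefore stays exact on the graded pieces of both filtrations used in (5.2). Triangulate each $\widetilde S$ so that the cut is a subcomplex. By the compatibilities above, the determinant isomorphism of (5.3) becomes the splitting of the last product in (5.2) into the simplices lying in $M_i$ and the remaining ones. These two factors define the required metrics. ∎

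## 6. The doubling formula

**Proposition 6.1.** *Let $X$ be arbitrary, with $F$ unimodular along the strata. If the metrics are products on the collar of $Y$, then*
$$2\delta(X)=\delta(X_{++})+\delta(X_{--}).$$

*Proof.* Give $X_{ij}$ the weight $ij\in\{\pm1\}$. A quantity that is independent of $i$, or independent of $j$, has weighted sum zero.

*A family of complexes.* On the collar of either piece, let $u\in[0,2)$ be the distance to $Y$. Let $J$ copy a form from the collar of the first piece to that of the second. Choose $\varphi(u)$ equal to $1$ near $0$ and supported in $[0,\frac12)$. On $C_{ij}=C_i^{\rm abs}\oplus C_j^{\rm rel}$ put
$$d_\epsilon(\omega,\eta)=(d\omega,\ d\eta+\epsilon\,d\varphi\wedge J\omega),$$
$$\|(\omega,\eta)\|_\tau^2=\|\omega\|^2+\|\eta+\tau\varphi J\omega\|^2,$$
for $\epsilon,\tau\in[0,1]$.

At $(\epsilon,\tau)=(1,1)$, the map $(\omega,\eta)\mapsto(\omega,\eta+\varphi J\omega)$ is an isometric isomorphism onto $C(X_{ij})$, compatible with (5.3). At $(0,0)$ we have the orthogonal direct sum. All these complexes are uniformly tame, since they differ by bounded perturbations and changes of inner product.

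For each $\epsilon$, the long exact sequence identifies $\det H^*(C_{ij},d_\epsilon)$ with
$$\det H^*(C_i^{\rm abs})\otimes\det H^*(C_j^{\rm rel}).$$
The weighted tensor product of these four lines is canonically trivial. Call its canonical element $\mathbf 1$.

*Cancellation.* We claim that in each degree $q$,
$$\sum_{i,j}ij\operatorname{Tr}(a\,e^{-t\Delta_{ij,q}})=O(t^\infty)\tag{6.1}$$
uniformly in $\epsilon,\tau$. Here $a$ is the identity, the projection onto the second summand, or the endomorphism $\alpha$ for the variation of $\tau$.

Extend $u$ by the constant $2$ on both pieces. Lipschitz functions of $u$ commute with $\varphi J$ and with $d\varphi\wedge J$. They are therefore self-adjoint for every $\tau$ and satisfy the Leibniz rule for every $d_\epsilon$. So the proof of Lemma 3.3 applies to them.

Split the trace into three parts: $u\le1$ on both pieces, $u>1$ on the first piece, and $u>1$ on the second. Up to $O(t^\infty)$, the first part is independent of $i$ and $j$, the second is independent of $j$, and the third is independent of $i$. This proves (6.1).

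By (6.1), the weighted Ray–Singer metric is defined for all $\epsilon,\tau$. Let $Q(\epsilon,\tau)$ be the norm of $\mathbf 1$. Clearly $Q(0,0)=1$. By Lemma 5.4, $\mathbf 1$ has Reidemeister norm one. Thus
$$\log Q(1,1)=\delta(X_{++})+\delta(X_{--})-2\delta(X),$$
and it remains to prove that $Q(1,1)=Q(0,0)$.

*Step 1: $Q(1,1)=Q(1,0)$.* This follows from Lemma 5.1 and (6.1).

*Step 2: $Q(\epsilon,0)$ is constant for $\epsilon>0$.* The map $(\omega,\eta)\mapsto(\omega,\eta/\epsilon)$ carries $d_\epsilon$ to $d_1$. It carries the inner product to $\|\omega\|^2+\epsilon^2\|\eta\|^2$. On the determinant line it acts by $\epsilon^{-\chi(C_j^{\rm rel})}$, and these factors cancel in the weighted product. For this family of inner products, $\alpha$ is $2/\epsilon$ times the projection onto the second summand. So Lemma 5.1 and (6.1) apply again.

*Step 3: $Q(\epsilon,0)$ is continuous at $\epsilon=0$.* Fix $\lambda_0>0$ below all nonzero eigenvalues of the four Laplacians at $\epsilon=0$. Let $P_\epsilon$ be the spectral projection onto $[0,\lambda_0]$. The difference $D_\epsilon-D_0$ is bounded, with norm $O(\epsilon)$. So for small $\epsilon$, the complexes $(P_\epsilon C_{ij},d_\epsilon)$ have constant finite dimension in each degree and vary continuously.

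The Ray–Singer metric is the product of two factors. One is the metric on $\det H^*\cong\det(P_\epsilon C_{ij})$ given by the inner product on $P_\epsilon C_{ij}$. The other is the contribution to (5.1) of the eigenvalues above $\lambda_0$.

For the second factor, consider
$$\theta_{q,\epsilon}(t)=\sum ij\operatorname{Tr}\big(e^{-t\Delta_{ij,q}}(1-P_\epsilon)\big).$$
The weighted sum of the ranks of $P_\epsilon$ in degree $q$ is zero, as it is at $\epsilon=0$. By (6.1), $\theta_{q,\epsilon}=O(t)$ uniformly as $t\to0$. It also decays exponentially at infinity, uniformly in $\epsilon$. Hence $\mathcal M(\theta_{q,\epsilon})=\int_0^\infty\theta_{q,\epsilon}\,dt/t$ is continuous in $\epsilon$, by dominated convergence.

For the first factor we must allow the cohomology to jump. Let $V''$ be the harmonic forms of $C_i^{\rm abs}$. The forms in $d\varphi\wedge JV''$ are closed in $C_j^{\rm rel}$. Let $V'\subset C_j^{\rm rel}$ be spanned by the harmonic forms, the exact parts of these closed forms, and the coexact primitives of those exact parts. Then $V'\to C_j^{\rm rel}$ is a quasi-isomorphism.

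The fixed finite-dimensional space $V=V''\oplus V'$ is a subcomplex for every $d_\epsilon$. By the five lemma, its inclusion in $C_{ij}$ is a quasi-isomorphism. The identification given by the long exact sequence is
$$\det H^*(C_{ij},d_\epsilon)\cong\det V=\det V''\otimes\det V'\cong\det H^*(C_i^{\rm abs})\otimes\det H^*(C_j^{\rm rel}),$$
and its last map is independent of $\epsilon$.

Finally, $P_\epsilon:(V,d_\epsilon)\to(P_\epsilon C_{ij},d_\epsilon)$ is a continuous family of quasi-isomorphisms. The induced map of determinant lines is given by the torsion of its acyclic mapping cone, so it is continuous in $\epsilon$. Hence the first factor is continuous too. ∎

## 7. Proofs of the comparison theorems

### 7.1. The equality in Theorem A

In this subsection all strata have odd dimension, all metrics are even, and $F$ is unimodular along the strata. By Corollary 5.2 and Lemma 5.3, $\delta$ depends only on the isomorphism class of $(X,F)$. Proposition 6.1 therefore holds for every cut.

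**Step 1: products.** Let $Z$ be compact with even-dimensional strata, carrying a flat bundle that is unimodular along them. Fix an odd number $b$. For a closed $b$-manifold $B$, put $e(B)=\delta(B\times Z)$, with coefficients pulled back from $Z$. We show that $e=0$.

The function $e$ is additive under disjoint union. Put $s_k=e(S^k\times S^{b-k})$. Apply the doubling formula to
$$S^b=(S^k\times D^{b-k})\cup(D^{k+1}\times S^{b-k-1}).$$
It gives
$$2e(S^b)=s_k+s_{k+1}\qquad(0\le k<b).$$
Since $S^0$ consists of two points, also $s_0=s_b=2e(S^b)$. Thus $s_k=s_0$ for even $k$, and $s_k=0$ for odd $k$. Because $b$ is odd, all $s_k$ and $e(S^b)$ vanish.

Suppose $B'$ is obtained from $B$ by surgery on $S^k\times D^{b-k}$. Applying the doubling formula to both manifolds gives
$$2e(B')-2e(B)=s_{k+1}-s_k=0.$$
Adding or deleting a sphere does not change $e$ either. The manifold $B\sqcup B$ bounds $B\times[0,1]$, so by Morse theory it arises from the empty manifold by these operations. Hence $2e(B)=0$.

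**Step 2: fibre bundles.** Suppose that $\pi:X\to B$ is a locally trivial bundle of stratified spaces over a closed odd-dimensional manifold. We show that $\delta(X)=0$.

Cover $B$ by open sets $U_1,\dots,U_k$ such that $(X,F)$ is a product over each component of each $U_\nu$. Small balls have this property, because $F$ is flat. We induct on $k$. The case $k=1$ is Step 1.

For $k>1$, take a subordinate partition of unity $\varphi_\nu$ and a regular value $c\in(0,1)$ of $\varphi_1$. Cut along $\gamma=(c-\varphi_1)\circ\pi$. By (2.2), the doubles are the pullbacks of $(X,F)$ to the closed manifolds
$$B_\pm=\{(y,u)\in B\times\mathbb R:u^2=\pm(c-\varphi_1(y))\}.$$
Now $B_-$ maps into $U_1$, and $B_+$ maps into $U_2\cup\dots\cup U_k$. Both doubles have $\delta=0$ by induction. So $\delta(X)=0$.

**Step 3: induction on depth.** A space of depth zero is a bundle over itself, with a point as fibre. Step 2 applies to it.

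If the depth is positive, the strata of maximal depth are disjoint closed manifolds of odd dimension. Let $M_-$ be the union of small tubes $\{x\le\epsilon\}$ around them. By (2.1), the double of each tube is a bundle over its stratum with fibre $\Sigma L$. So $\delta(X_{--})=0$ by Step 2. The other double has smaller depth, so $\delta(X_{++})=0$ by induction. Proposition 6.1 gives $\delta(X)=0$. ∎

### 7.2. The three cases of Theorem A, and Corollary B

In case 3, $\mathcal D_S$ is trivial on every singular stratum and equals $\det F$ on the regular ones.

In case 2, the monodromy along a loop in a singular stratum $S$ is induced by an automorphism of $(L,F)$. It preserves the flat metric of $F$, and it preserves the orientation of $L^\circ$ up to an overall sign. Let $m_j$ be the absolute value of its determinant on $IH^j(L;F)$.

All strata of $L$ have odd dimension. By Corollary 5.2 the automorphism preserves the Ray–Singer metric of $L$, so $\prod_jm_j^{(-1)^j}=1$. All codimensions in $L$ are even, so Poincaré duality for intersection cohomology [GM] gives $m_jm_{\ell-j}=1$. Since $\ell$ is odd,
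$$1=\prod_jm_j^{(-1)^j}=\Big(\prod_{j\le\ell/2}m_j^{(-1)^j}\Big)^2.$$
Thus the holonomy of $\mathcal D_S$ has absolute value one.

In case 1, $\mathcal L$ is quasi-isomorphic to $\mathcal I\otimes\mathbb R$, where $\mathcal I$ is Deligne's sheaf for the lattice. A finitely generated abelian group $A$ has an integral determinant line inside $\det(A\otimes\mathbb R)$ [KM]. This line is generated by $|\operatorname{Tors}A|^{-1}$ times the wedge of a basis of the free part.

Applying this to the stalk cohomology of $\mathcal I$ gives a flat lattice in each $\mathcal D_S$. Let $\mu_S$ give its generators norm one. This completes the proof of Theorem A.

Both isomorphisms in (5.2) are then defined over $\mathbb Z$. So a generator of the integral determinant of $IH^*_{\mathbb Z}$ has Reidemeister norm one. Its $L^2$ norm is
$$\prod_q\big(R_q/|\operatorname{Tors}IH^q_{\mathbb Z}|\big)^{(-1)^q}.$$
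Theorem A and (5.1) now give Corollary B. ∎

### 7.3. Proof of Theorem C

**Part 1.** Put
$$\delta'(X)=\delta(X,F\otimes E)-m\,\delta(X,F).$$
Locally on $X$, the bundle $F\otimes E$ is isometrically isomorphic to $F^{\oplus m}$ as a flat bundle. Along a straight line of metrics $g,h$, Lemma 3.3 and a partition of unity therefore give
$$\operatorname{Str}(\alpha e^{-t\Delta_{F\otimes E}})-m\operatorname{Str}(\alpha e^{-t\Delta_F})=O(t^\infty).$$
By Lemma 5.1, $\delta'$ is independent of $g$ and $h$. Hence it satisfies the doubling formula for every cut.

We induct on the number $k$ of open sets $U_\nu$ needed to cover $X$ so that $E$ is trivial, as a flat orthogonal bundle, on each. If $k=1$, then $\delta'=0$.

Otherwise, take a subordinate controlled partition of unity $\varphi_\nu$. By Sard's theorem, some $c\in(0,1)$ is a regular value of $\varphi_1$ on every stratum. Cut along $\gamma=c-\varphi_1$. By (2.2), $X_{--}$ needs one trivializing set and $X_{++}$ needs at most $k-1$. Hence $\delta'(X)=0$.

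**Part 2.** Let $U$ be any neighbourhood of the closure $\Gamma$ of the even-dimensional strata. Choose a cut with $\Gamma\subset M_-\setminus Y$ and $M_-\subset U$. By Corollary 5.2, making the metrics products near $Y$ does not change $\delta(X)$.

All strata of $X_{++}$ have odd dimension, so $\delta(X_{++})=0$ by Theorem A. Therefore $\delta(X)=\frac12\delta(X_{--})$, and $X_{--}$ is built from the data on $U$. ∎
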